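# Cancellation of factorials and primes of ordinary reduction

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider polynomial solutions modulo primes $p$, of degree $O(p)$, of a linear differential system that satisfies the condition of cancellation of factorials. We prove that the algebraic points of height at most $H$ at which they vanish for a fixed positive proportion of $p$ lie on a hypersurface of degree $O(H^c)$. The degrees of the points are unrestricted. Applied to Hasse invariants, this shows that in a generically ordinary family of smooth projective varieties, the fibres of bounded height with only finitely many ordinary primes are not Zariski dense. Over $\mathbb Q$, almost all genus three curves $y^2=x^7+ux+u$ are ordinary at a set of primes of positive upper density, and almost all hypersurfaces of Dwork type are Frobenius split at such a set.

Bibliography: 29 titles.

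## 1. Introduction

The arithmetic theory of $G$-functions deals with their values at algebraic points near the origin. A $G$-function can also be truncated and evaluated modulo $p$, for all $p$ at once. The point need not be small, but it becomes hard even to decide whether the value is zero.

**Example 1.** The polynomial $\sum_{k<p/2}\binom{2k}{k}^2(x/16)^k$ satisfies a hypergeometric equation modulo $p$. It vanishes at $\xi$ exactly when the Legendre curve with parameter $\xi$ is supersingular. For rational $\xi\ne0,1$ its value is non-zero for at least half of the primes. The usual proof depends on the trace of Frobenius being smaller than $p$.

**Example 2.** The polynomial $\sum_{k<p/5}\frac{(5k)!}{k!^5}(x/5^5)^k$ plays the same role for a family of quintic threefolds. The trace now has size $p^{3/2}$, and that proof does not give even infinitely many primes with non-zero value.

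**Example 3.** The polynomial $x^p-x$ satisfies $y''=0$ modulo $p$, and it vanishes at each rational point for all large $p$.

Let $x=(x_1,\dots,x_d)$ and $\partial_i=\partial/\partial x_i$. Consider an integrable system
$$\partial_i\mathbf y=Q_i\mathbf y,\qquad i=1,\dots,d,\tag{1}$$
where the $Q_i$ are $m\times m$ matrices over $\mathbb Q(x)$. Fix a non-zero $q\in\mathbb Z[x]$ such that the $qQ_i$ have entries in $\mathbb Z[x]$. Let $s$ bound the degrees of $q$ and of these entries, and put $U=\{q\neq0\}\subset\mathbb A^d$. For a multi-index $\nu$, define $Q^{[\nu]}$ by $\partial^\nu\mathbf y=Q^{[\nu]}\mathbf y$. The entries of $q^{|\nu|}Q^{[\nu]}$ lie in $\mathbb Z[x]$ and have degree at most $s|\nu|$.

**Definition 1.** The system (1) has *cancellation of factorials* if there are a constant $\Psi$ and positive integers $\psi_k\le\Psi^k$ such that $\psi_kq^{|\nu|}Q^{[\nu]}/\nu!$ has entries in $\mathbb Z[x]$ whenever $|\nu|\le k$.

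**Definition 2.** Let $\mathcal P$ be a set of primes and let $\delta\ge0$. Vectors $\mathbf w_p\in\mathbb F_p[x]^m$, $p\in\mathcal P$, form a *family of solutions of slope $\delta$* if the first coordinate $y_p$ of $\mathbf w_p$ is a non-zero polynomial and
$$\deg\mathbf w_p\le\delta p+O(1),\qquad q\,\partial_i\mathbf w_p-(qQ_i)\mathbf w_p\in\mathbb F_p[x]\,\mathbf w_p,\quad i=1,\dots,d.\tag{2}$$

Thus only the line spanned by $\mathbf w_p$ is required to be horizontal.

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend a standard absolute value of $\mathbb Q$, and put $d_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. For $\xi\in K^d$ put
$$\|\xi\|_v=\max(1,|\xi_1|_v,\dots,|\xi_d|_v),\qquad H(\xi)=\prod_v\|\xi\|_v^{d_v}.$$
For $p\in\mathcal P$, let $\theta_p(\xi)$ be the sum of the $d_v$ over those $v\mid p$ at which $\xi$ is integral and $y_p(\xi)\equiv0$. Put $\theta_p(\xi)=0$ for $p\notin\mathcal P$, and
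$$\theta(\xi)=\liminf_{z\to\infty}\frac1{\pi(z)}\sum_{p\le z}\theta_p(\xi).$$
These quantities do not depend on $K$.

A smooth projective variety over a finite field is *ordinary* if its Newton and Hodge polygons agree in every degree. For an abelian variety this means that the $p$-rank equals the dimension. For a smooth projective $V$ over $K$, let $o_p(V)$ be the sum of the $d_v$ over the places $v\mid p$ of good ordinary reduction, and put
$$o(V)=\limsup_{z\to\infty}\frac1{\pi(z)}\sum_{p\le z}o_p(V).$$
If $o(V)>0$, then $V$ has infinitely many ordinary primes. For $K=\mathbb Q$, the number $o(V)$ is their upper density.

## 2. Background of the problem

Definition 1 is due to Galochkin [1]. The Chudnovskys [2] proved that the condition holds when $d=1$ and the system has a solution consisting of $G$-functions linearly independent over $\mathbb C(x)$. Zudilin [3], whose paper is our starting point, found explicit constants for hypergeometric systems and used them to prove the irrationality of values near the origin.

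The condition also holds for the Gauss–Manin connection of every smooth projective family defined over a number field. See [4, Chs. IV, V] for $d=1$, and [5], [6] in general. It does not depend on the basis or on $q$, and by Leibniz's rule it passes to tensor and exterior products. Bombieri [7] used it to bound *from above* the heights of points at which $G$-values satisfy a global relation. Much less is known about values modulo $p$ (see [8]). For these we shall bound the heights of exceptional points *from below*.

A conjecture attributed to Serre says that an abelian variety over a number field has infinitely many ordinary primes, indeed a positive density of them. It is known for elliptic curves, for abelian surfaces [9], [10], and in its analogue for K3 surfaces [11]. In higher dimension the known cases require extra endomorphisms or a small Mumford–Tate group [12]–[14]. We know of no abelian threefold in the literature whose Galois image is open in $\mathrm{GSp}_6$ and which is proved to have infinitely many ordinary primes. The weak ordinarity conjecture of Mustață and Srinivas [15] is the corresponding assertion for $H^k(V,\mathcal O)$. It is open for Calabi–Yau hypersurfaces of dimension at least three (see [16]).

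We prove a general theorem on the zeros of the $y_p$ (Theorem 1), with the following consequences.

- In a generically ordinary family over a base of any dimension, the fibres of bounded height with finitely many ordinary primes lie over a proper closed subset (Theorem 3). Over a curve, there are only finitely many such fibres.
- Over every number field of large enough degree, almost all smooth hypersurfaces of a given dimension and degree have infinitely many ordinary primes (Corollary 2).
- Of the $\asymp H^2$ rational $u$ of height at most $H$, all but $O(H^{9/7+\varepsilon})$ give a curve $y^2=x^7+ux+u$ whose ordinary primes have positive upper density (Theorem 4). A similar statement holds for Example 2 and its analogues in all dimensions (Theorem 2).

The proof uses an interpolation determinant along the leaves of a foliation, as in Bost [17], with a zero estimate of Shidlovskii's type. Playing divisibility by many primes against size is the idea of Gallagher's larger sieve [18] and of the $p$-adic determinant method [19]. That Padé problems detect Hasse invariants modulo $p$ is known from the theory of Atkin polynomials (see [20]).

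The new observation is that all the leaves attached to zeros of $y_p$ lie, modulo $p$, on one invariant hypersurface. The powers of its equation make the determinant divisible by a high power of $p$. With forms of degree $D$, the total gain grows like $\log D$, and so exceeds any fixed height.

## 3. Estimates for solutions of the adjoint system

Throughout §§3–5 the system (1) has cancellation of factorials, and a family of solutions of slope $\delta$ is given. The constants $c,c_1,c_2,c_3$ depend only on these data.

Let $\mathbf e=(1,0,\dots,0)$. For $\xi\in U(\mathbb C)$, let $Y_\xi(t)$ be the row of power series in $t=(t_1,\dots,t_d)$ defined by
$$\frac{\partial Y_\xi}{\partial t_i}=-Y_\xi(t)\,Q_i(\xi+t),\qquad Y_\xi(0)=\mathbf e.\tag{3}$$
A *form of degree $D$* is a polynomial $P(x,Y)$ homogeneous of degree $D$ in $Y=(Y_1,\dots,Y_m)$. We write
$$P_\xi(t)=P\bigl(\xi+t,Y_\xi(t)\bigr)=\sum_\nu P_{\xi,\nu}t^\nu .$$

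**Lemma 1.** *Let $\xi\in U(K)$ and $\chi_v(\xi)=\|\xi\|_v^s\max(1,|q(\xi)|_v^{-1})$. Let $P$ be a monomial of degree at most $n$ in $x$ and of degree $D$ in $Y$, and let $|\nu|\le T$. Then $P_{\xi,\nu}\in K$ and*
$$|P_{\xi,\nu}|_v\le\|\xi\|_v^n\,\chi_v(\xi)^T\times\begin{cases}|\Pi|_v^{-1},&v\nmid\infty,\\ 2^{n+D}c^T,&v\mid\infty,\end{cases}$$
*where $c\ge1$ and $\Pi=\prod_{l=1}^D\psi_{[T/l]}\le\Psi^{T(1+\log D)}$.*

*Proof.* Every solution of (1) satisfies $Y_\xi(t)\mathbf y(\xi+t)=\mathbf e\,\mathbf y(\xi)$. Expanding $\mathbf y(\xi)$ by Taylor's formula about $\xi+t$ gives
$$Y_\xi(t)=\mathbf e\sum_\mu\frac{(-t)^\mu}{\mu!}Q^{[\mu]}(\xi+t).$$
Hence, for any $k\ge|\nu|$, the coefficient of $t^\nu$ in $Y_\xi$ has the form $B(\xi)/\psi_kq(\xi)^{|\nu|}$, with $B\in\mathbb Z[x]^m$ of degree at most $s|\nu|$. At a finite place its entries are at most $|\psi_k|_v^{-1}\chi_v(\xi)^{|\nu|}$. In a product of $D$ such coefficients, of orders $k_1\ge\dots\ge k_D$ with sum at most $T$, we have $k_l\le T/l$. This gives the first estimate.

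At an infinite place take the polydisc $|t_i|\le1/(c\chi_v(\xi))$ with $c$ large. On it $|q(\xi+t)|\ge|q(\xi)|/2$, so the entries of $Q_i(\xi+t)$ are $O(\chi_v(\xi))$, uniformly in $c$. By Gronwall's inequality the entries of $Y_\xi$ are at most $2$ there. So $|P_\xi|\le2^{n+D}\|\xi\|_v^n$, and Cauchy's inequality gives the second estimate. ∎

Let $I\subset\mathbb Q[x,Y]$ be the ideal generated by the forms $P$ with $P_\xi=0$ for all $\xi\in U(\mathbb C)$. Its extension $I_{\mathbb C}$ is the kernel of the homomorphism
$$\mathbb C[x,Y]\to\mathbb C[u,1/q(u)][[t]][z],\qquad x\mapsto u+t,\quad Y\mapsto zY_u(t),$$
so it is prime. Setting $t=0$ shows that
$$P(x,\mathbf e)=0\qquad\text{for all }P\in I.\tag{4}$$
Let $\rho(D)$ be the rank over $\mathbb Q[x]$ of the module of forms of degree $D$ modulo $I$. We fix an integer $e\ge1$ such that
$$\rho(D)=O(D^e).\tag{5}$$
One can always take $e=\max(1,m-1)$.

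For a finite set $S\subset\mathbb C^d$, let $\omega(S)$ be the least degree of a non-zero polynomial vanishing on $S$. We use the Waldschmidt–Skoda inequality [21, §7.5], which is obvious for $d=1$:

*If a non-zero polynomial $W$ has multiplicity at least $\mu\ge1$ at every point of $S$, then $\omega(S)\le d\deg W/\mu$.*

**Lemma 2.** *There is a constant $c_1$ with the following property. Let $D\ge3$, let $S\subset U(\mathbb C)$ be finite with $\omega(S)>c_1D^e\log D$, let $n$ be sufficiently large, and put $T=[n/\log D]$. Let $P$ be a complex form of degree $D$ with $\deg_xP\le n$. If $P_{\xi,\nu}=0$ for all $\xi\in S$ and $|\nu|\le T$, then $P\in I_{\mathbb C}$.*

*Proof.* Suppose that $P\notin I_{\mathbb C}$. The derivations
$$\nabla_i=\partial_i-\sum_l(YQ_i)_l\frac{\partial}{\partial Y_l}$$
satisfy $(\nabla_iP)_\xi=\partial P_\xi/\partial t_i$. The operators $q\nabla_i$ preserve $I_{\mathbb C}$ and raise the degree in $x$ by at most $s$.

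Let $F$ be the smallest $\nabla$-stable vector space over $\mathbb C(x)$ containing $P$ and the forms of degree $D$ in $I$. It has a basis $P_1,\dots,P_k$ of the following kind. One part consists of elements of $I$ chosen independently of $P$ and $n$. The other part consists of at most $\rho(D)$ forms, each obtained from $P$ by fewer than $\rho(D)$ applications of the $q\nabla_i$. So every $(P_i)_\xi$ with $\xi\in S$ has order at least $T-\rho(D)$. Let $W(x)$ be a non-zero maximal minor of the coefficient matrix of the $P_i$. Then
$$\deg W\le\rho(D)n+O_D(1).$$

Let $\Phi$ be a fundamental matrix of (1) on the universal cover of $U(\mathbb C)$. In the variables $Y\Phi(x)$, the $\nabla_i$ act by differentiating the coefficients. A subspace stable under such differentiation has a constant basis, namely its reduced echelon basis. Hence there is a space $V$ of forms with constant coefficients, with basis $R_1,\dots,R_k$, such that
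$$P_i(x,Y)=\sum_ja_{ij}(x)R_j\bigl(Y\Phi(x)\bigr)$$
with holomorphic $a_{ij}$. It follows that $W$ is a holomorphic multiple of $\det(a_{ij})$. On choosing a lift of $\xi$ to the cover, we also obtain
$$(P_i)_\xi(t)=\sum_ja_{ij}(\xi+t)\,R_j\bigl(\mathbf e\Phi(\xi)\bigr).\tag{6}$$

Let $E$ be the set of $\xi\in S$ at which all the $R_j(\mathbf e\Phi(\xi))$ vanish. For $\xi\in S\setminus E$, multiplying (6) by the adjugate matrix shows that $\det(a_{ij})$, and hence $W$, has multiplicity at least $T-\rho(D)$ at $\xi$. For large $n$ we conclude that
$$\omega(S\setminus E)\le2d\rho(D)\log D.\tag{7}$$

It remains to bound $\omega(E)$. Let $\mathcal G\subset U\times\mathrm{GL}_m$ be the Zariski closure of the graph of $\Phi$. It is irreducible and depends only on the system and $\Phi$. Let $d+r$ be its dimension. All its fibres over $U$ are non-empty, and so have dimension at least $r$.

The spaces $F_x=\{R(Y\Phi(x)):R\in V\}$ define a holomorphic map to a Grassmannian. Where $W\ne0$ it agrees with the rational map given by the $P_i$, so it is a morphism on $U$. The equality $F_x=\{R(YZ):R\in V\}$ is therefore a Zariski closed condition on $(x,Z)$, and holds on all of $\mathcal G$. Consequently, for $R\in V$ and $\xi\in E$, the polynomial $R(\mathbf eZ)$ vanishes on the whole fibre of $\mathcal G$ over $\xi$.

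Since $P\notin I_{\mathbb C}$, formula (6) shows that some $R(\mathbf eZ)$ is not identically zero on $\mathcal G$. Its zero set on $\mathcal G$ has dimension at most $d+r-1$ and degree at most $D\deg\mathcal G$. Impose $r$ generic affine linear equations on $Z$. The resulting set has dimension at most $d-1$, obeys the same degree bound, and still has a point over each $\xi\in E$. Its projection to $\mathbb C^d$ lies on a hypersurface of degree at most $D\deg\mathcal G$.

Thus $\omega(E)\le D\deg\mathcal G$. Together with (5) and (7), this gives $\omega(S)\le c_1D^e\log D$ for a suitable $c_1$, a contradiction. ∎

## 4. Divisibility of interpolation determinants

Order the monomials in $x,Y$ first by degree in $x$ and then lexicographically. A monomial is *standard* if it is not the leading monomial of an element of $I$. Let $N(n,D)$ be the number of standard monomials of degree at most $n$ in $x$ and of degree $D$ in $Y$. By (4), $N(n,D)\ge1$.

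**Lemma 3.** *For $0\le a\le n$ and $0\le j\le D$,*
$$N(n-a,D-j)\ge N(n,D)\Bigl(1-\frac{da}n-\frac{mj}D\Bigr).$$

*Proof.* Consider a set of monomials in $r$ variables that is closed under taking divisors and has $M_k$ elements of degree $k$. Let each element of degree $k$ give, to its quotient by the $i$th variable, a weight equal to its $i$th exponent. Each gives away $k$ in total, and each element of degree $k-1$ receives at most $k+r-1$. Hence $kM_k\le(k+r-1)M_{k-1}$.

Divisors of standard monomials are standard. Apply the inequality to $Y$, and to $x$ together with a homogenizing variable. Iteration gives
$$\frac{N(n-a,D-j)}{N(n,D)}\ge\prod_{i=1}^d\frac{n-a+i}{n+i}\prod_{i=1}^{m-1}\frac{D-j+i}{D+i},$$
which implies the assertion. ∎

Let $S\subset U(K)$ be finite and put $N=N(n,D)$. Choose $N$ pairs $(\xi,\nu)$ with $\xi\in S$ and $|\nu|\le T$, and form the determinant
$$\Delta=\det(P_{\xi,\nu})\in K.\tag{8}$$
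Its rows are indexed by these pairs, and its columns by the $N$ standard monomials $P$.

**Lemma 4.** *Let $p\in\mathcal P$ exceed a bound depending only on the system, $S$ and $K$, and let $v\mid p$. Let $\tau_v$ be the proportion of rows of* (8) *for which $y_p(\xi)\equiv0$ at $v$. Put*
$$\eta_p=\frac{d\deg\mathbf w_p}n+\frac mD .$$
*Then, with the normalization $\operatorname{ord}_vp=1$,*
$$\operatorname{ord}_v\Delta\ge N\Bigl(\frac{\tau_v^2}{2\eta_p}-\frac12-\frac T{p-1}\Bigr).$$

*Proof.* We may assume that $p$ is unramified in $K$, that every $\xi\in S$ is $v$-integral with $q(\xi)$ a unit, and that the reduced Gröbner basis of $I$ has coefficients in $\mathbb Z_{(p)}$.

The image $A$ of $\mathbb Z_{(p)}[x,Y]$ modulo $I$ is then free on the standard monomials. Reduction to standard monomials preserves the degree in $Y$ and does not raise the degree in $x$. Since $I_{\mathbb C}$ is prime, $A/pA$ is a domain for all large $p$, by the Bertini–Noether theorem.

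Lift $\mathbf w_p$ to $\mathbf w\in\mathbb Z[x]^m$ of the same degree $b$, and put $h(x,Y)=Y\mathbf w(x)$. Since $h(x,\mathbf e)\equiv y_p\not\equiv0$, property (4) shows that $h$ is non-zero in $A/pA$.

Let $\mathcal R$ be the ring of series $\sum a_\nu t^\nu/\nu!$ with all $a_\nu\in\mathcal O_v$. It is stable under differentiation and contains $\mathcal O_v[[t]]$. By (3) it contains the entries of $Y_\xi$ for $\xi\in S$. By (2) and (3),
$$\frac{\partial h_\xi}{\partial t_i}=Y_\xi\cdot(\partial_i\mathbf w-Q_i\mathbf w)(\xi+t)\in\mathcal Rh_\xi+p\mathcal R .$$
By induction all derivatives of $h_\xi$ lie in this ideal. If $y_p(\xi)\equiv0$ at $v$, then $h_\xi(0)\in p\mathcal O_v$, so every derivative of $h_\xi$ at $0$ lies in $p\mathcal O_v$. Thus
$$h_\xi\in p\mathcal R\qquad\text{whenever }y_p(\xi)\equiv0\text{ at }v.\tag{9}$$

Let $L(n,D)\subset A/pA$ be the space of forms of degree $D$ with $\deg_x\le n$. In it we have a decreasing filtration
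$$L_j=h^jL(n-jb,D-j),$$
where $L_j=0$ if an argument is negative. Multiplication by $h$ is injective, so Lemma 3 gives $\operatorname{codim}L_j\le j\eta_pN$. This bound also holds when an argument is negative, because then $j\eta_p>1$.

Choose a basis of $L_0$ adapted to the filtration. Lift each element of level $j$ to a form $h^jP'$, with $P'$ defined over $\mathbb Z_{(p)}$. Using these forms as the columns of (8) multiplies $\Delta$ by a unit.

Since $\operatorname{ord}_v\nu!\le T/(p-1)$, every entry of the new matrix has order at least $-T/(p-1)$. By (9), an entry in a column of level $j$ and in a row with $y_p(\xi)\equiv0$ has order at least $j-T/(p-1)$. In any term of the expansion of the determinant, at least $(\tau_v-j\eta_p)N$ of these rows are matched with columns of level at least $j$. Hence
$$\operatorname{ord}_v\Delta\ge N\sum_{j\ge1}\max(0,\tau_v-j\eta_p)-\frac{NT}{p-1}.$$
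The sum is at least $\tau_v^2/(2\eta_p)-\tau_v/2$. ∎

## 5. Zeros of solutions modulo primes

**Theorem 1.** *Suppose that the system* (1) *has cancellation of factorials, that $(\mathbf w_p)$ is a family of solutions of slope $\delta$, and that $e$ satisfies* (5). *Let $0<\theta\le1$ and $\varepsilon>0$. There is a constant $C$ such that, for every $H\ge1$, all points $\xi\in U(\overline{\mathbb Q})$ with*
$$H(\xi)\le H,\qquad\theta(\xi)\ge\theta$$
*lie on a hypersurface of degree at most*
$$C\,H^{2d\delta e/\theta^2+\varepsilon}.\tag{10}$$
*In particular, for $d=1$ the number of these points is at most* (10).

*Proof.* The polynomials of bounded degree form a finite-dimensional space. So it suffices to bound $\omega(S)$ by (10) for each finite set $S$ of such points. Choose $K$ with $S\subset U(K)$.

Suppose that $\omega(S)>c_1D^e\log D$ for some $D\ge3$. Keep $S$ and $D$ fixed, let $n$ be large, and put
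$$\ell=\log D,\qquad T=[n/\ell],\qquad z=n\ell/D,\qquad\Lambda=\log(n/z)=\ell-\log\ell .$$
By Lemma 2, the rows of (8) can be chosen so that $\Delta\ne0$. We apply the product formula. Let $\Sigma$ be the set of places over primes $p\in\mathcal P$ with $z<p\le n$.

Outside $\Sigma$ we use Lemma 1. Its bounds are all at least $1$, so we may extend their sum over all places. We have
$$\sum_vd_v\log\chi_v(\xi)\le2s\log H+O(1),\qquad \log N!=O_D(N\log n).$$
Therefore, for large $n$,
$$\frac1{Nn}\sum_{v\notin\Sigma}d_v\log|\Delta|_v\le\Bigl(1+\frac{2s}\ell\Bigr)\log H+c_2.\tag{11}$$

On $\Sigma$ we use Lemma 4, which applies because $z\to\infty$. For these primes $\eta_p\le\sigma p/n$, where $\sigma=d\delta+(m+1)/\ell$. By the prime number theorem,
$$\sum_{z<p\le n}\frac{\log p}p=\Lambda+o(1),\qquad\sum_{z<p\le n}\Bigl(\frac12+\frac T{p-1}\Bigr)\log p\le2n .$$
For each $\xi\in S$, partial summation and the hypothesis $\theta(\xi)\ge\theta$ give
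$$\sum_{z<p\le n}\theta_p(\xi)\frac{\log p}p\ge\theta\Lambda-2 .$$
The sum $\sum_{v\mid p}d_v\tau_v$ is the average of $\theta_p(\xi)$ over the rows. Using $\tau_v^2\ge2\theta\tau_v-\theta^2$, we find
$$\sum_{v\in\Sigma}d_v\tau_v^2\frac{\log p}p\ge\theta^2\Lambda-5 .$$
Consequently
$$\frac1{Nn}\sum_{v\in\Sigma}d_v\log|\Delta|_v\le-\frac{\theta^2\Lambda-5}{2\sigma}+2.\tag{12}$$

The left-hand sides of (11) and (12) add up to zero. Hence
$$\theta^2(\ell-\log\ell)\le\Bigl(2d\delta+\frac{c_3}\ell\Bigr)\log H+c_3.\tag{13}$$

Now put $a=2d\delta/\theta^2+\varepsilon/(2e)$ and $D=\lceil C_0H^a\rceil$. Then $\log H\le\ell/a$ and $2d\delta/a<\theta^2$. So (13) is false if $C_0$ is large enough, independently of $H$ and $S$. For this $D$ we must have $\omega(S)\le c_1D^e\log D$, which gives (10). ∎

**Remark.** In Example 3 take $\mathbf w_p=(x^p-x,-1)$, so that $d=\delta=e=1$. All $\asymp H^2$ rational points of height at most $H$ have $\theta(\xi)=1$. The exponent in (10) is therefore attained in this example, up to $\varepsilon$. For $d=1$, the theorem applies to almost all rational points as soon as $\delta e<1$.

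## 6. Application to truncated hypergeometric series

Let $m\ge2$, and let $0<\alpha_1\le\dots\le\alpha_m<1$ be rational. Assume that multiplication by any integer prime to their denominators permutes the $\alpha_i$ modulo $1$. For large $p$ put
$$F_p(x)=\sum_{k=0}^{p-1}\frac{(\alpha_1)_k\cdots(\alpha_m)_k}{k!^m}x^k\in\mathbb F_p[x],$$
where $(\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1)$.

**Theorem 2.** *For all but $O(H^{2(m-1)\alpha_1+\varepsilon})$ rational $\xi$ of height at most $H$, the primes with $F_p(\xi)\not\equiv0\pmod p$ have positive upper density.*

*In particular, let $r\ge3$. For all but $O(H^{2-4/r+\varepsilon})$ rational $\xi$ of height at most $H$, the Calabi–Yau hypersurface*
$$\xi z_1^r+z_2^r+\dots+z_r^r=r\,z_1\cdots z_r\tag{14}$$
*is Frobenius split modulo a set of primes of positive upper density.*

*Proof.* Put $\vartheta=x\,d/dx$. The untruncated series is a $G$-function annihilated by
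$$\vartheta^m-x(\vartheta+\alpha_1)\cdots(\vartheta+\alpha_m).$$
This operator is irreducible, since no $\alpha_i$ is an integer. By [2], its companion system has cancellation of factorials.

By hypothesis $p\alpha_1=[p\alpha_1]+\alpha_i$ for some $i$. So $p$ divides $(\alpha_i)_k$ for $k>[p\alpha_1]$, and $\deg F_p\le\alpha_1p$. The coefficients of $F_p$ then satisfy the hypergeometric recurrence modulo $p$ for every $k$. Thus the vectors $(F_p,\vartheta F_p,\dots,\vartheta^{m-1}F_p)$ form a family of solutions of slope $\alpha_1$. Apply Theorem 1 with $e=m-1$ and $\theta=1$.

Write (14) as $f=0$. By Fedder's criterion [22], it is Frobenius split exactly when the coefficient of $(z_1\cdots z_r)^{p-1}$ in $f^{p-1}$ is non-zero modulo $p$. This coefficient is
$$\sum_{k<p/r}\frac{(p-1)!}{k!^r\,(p-1-rk)!}\,\xi^k(-r)^{p-1-rk}\equiv\sum_{k<p/r}\frac{(rk)!}{k!^r}\Bigl(\frac\xi{r^r}\Bigr)^k .$$
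The right-hand side is $F_p(\xi)$ for $m=r-1$ and $\alpha_i=i/r$. ∎

For the quintics of Example 2, the number of exceptions is $O(H^{6/5+\varepsilon})$.

## 7. Ordinary primes for families of projective varieties

We recall the facts needed about a smooth projective family over a smooth base in characteristic zero. Spread it out and reduce modulo a large prime $p$. The de Rham bundles $\mathcal H^k$ carry the Hodge filtration $\mathrm{Fil}^r$ and the increasing conjugate filtration $\mathrm{Con}_r$.

1. The $\mathrm{Con}_r$ are subbundles, horizontal for the Gauss–Manin connection and compatible with base change. The quotient $\mathrm{Con}_r/\mathrm{Con}_{r-1}$ is the Frobenius pullback of $\mathrm{Fil}^r/\mathrm{Fil}^{r+1}$ [23, §2.3].
2. The same holds for the logarithmic de Rham bundles of a semistable family over a complete curve [24].
3. A fibre is ordinary if and only if $\mathcal H^k=\mathrm{Fil}^r\oplus\mathrm{Con}_{r-1}$ at that point for all $k$ and $r$. This is a standard consequence of Mazur's theorem [25].

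**Lemma 5.** *Let $X$ be a smooth projective family over a dense open subset of $\mathbb A^d_{\mathbb Q}$. After shrinking the base, there are a system* (1) *with cancellation of factorials, a number $\delta$, and vectors $\mathbf w_p$ satisfying* (2) *for all large $p$, such that the zeros of $y_p$ in $U(\overline{\mathbb F}_p)$ are exactly the points with non-ordinary fibre.*

*Suppose that $d=1$ and the fibres are curves of genus $g$. Let $\varphi:\Gamma\to\mathbb P^1$ be a finite cover over which the family becomes semistable, and let $\bar\lambda$ be the determinant of its Hodge bundle on $\Gamma$. Then one can take*
$$\delta=\frac{\deg\bar\lambda}{\deg\varphi},\qquad e=\frac{g(g+1)}2 .$$

*Proof.* Let $a(k,r)$ be the rank of $\mathrm{Fil}^r\mathcal H^k$, and put
$$\mathcal M=\bigotimes_{1\le r\le k}\Lambda^{a(k,r)}\mathcal H^k,\qquad\lambda=\bigotimes_{1\le r\le k}\det\mathrm{Fil}^r\mathcal H^k\subset\mathcal M .$$
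For curves, keep only the factor $k=r=1$.

Shrink the base so that $\mathcal M$ has a basis $\beta_1,\dots,\beta_m$ with $\beta_1$ generating $\lambda$. Define $Q_i$ by $\nabla_i\beta_l=\sum_j(Q_i)_{lj}\beta_j$, where $\nabla$ is the Gauss–Manin connection. By the results quoted in §2, this system has cancellation of factorials.

Modulo $p$, the projections $\mathcal H^k\to\mathcal H^k/\mathrm{Con}_{r-1}$ and fact 1 give a surjection
$$\phi_p:\mathcal M\to\lambda^{\otimes p}$$
with horizontal kernel. Let $\mathbf w_p$ be the vector of coprime polynomials proportional to $(\phi_p(\beta_1),\dots,\phi_p(\beta_m))$. The factor of proportionality is a unit on $U$ modulo $p$. By fact 3, $y_p$ vanishes exactly at the non-ordinary points.

Since the kernel is horizontal, $q\,\partial_i\mathbf w_p-(qQ_i)\mathbf w_p$ is a rational multiple of $\mathbf w_p$. It is a polynomial multiple, because the entries of $\mathbf w_p$ are coprime.

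To bound the degree, first let $d=1$. By semistable reduction [26], the family has a semistable model over some finite cover $\varphi:\Gamma\to\mathbb P^1$. Let $\bar{\mathcal M}$ and $\bar\lambda$ be the logarithmic extensions of $\mathcal M$ and $\lambda$. By fact 2, $\phi_p$ extends to a map $\bar{\mathcal M}\to\bar\lambda^{\otimes p}$. The poles of the $\beta_l$ are bounded by a divisor independent of $p$. So the $\phi_p(\beta_l)$ are sections of one line bundle of degree $p\deg\bar\lambda+O(1)$, whence
$$\deg\varphi\cdot\deg\mathbf w_p\le p\deg\bar\lambda+O(1).$$

For $d>1$, apply this argument to the line $x=a+bt$ over the field $\mathbb Q(a,b)$, where $a,b$ are $d$-tuples of indeterminates. The cover and the semistable model spread out over a finite extension of a localization of $\mathbb Z[a,b]$. For large $p$ they therefore specialize to the generic line over $\mathbb F_p(a,b)$. Restriction to that line preserves both the degree of $\mathbf w_p$ and the coprimality of its entries. This gives the required bound.

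Finally, for a family of curves, $Y_\xi(t)$ is the coordinate row of the horizontal section through $\beta_1(\xi)$. Parallel transport preserves the cup product, so this section stays in the cone over the Lagrangian Grassmannian of $\mathcal H^1$. That Grassmannian has dimension $g(g+1)/2$, which gives (5). ∎

Let $B$ be an irreducible variety of dimension $d\ge1$ over a number field, regarded as a scheme over $\mathbb Q$. Let $X\to B$ be a smooth projective family.

**Definition 3.** Let $\mathcal P$ be the set of primes $p$ for which the points with ordinary fibre are dense in $B$ modulo $p$. The family is *generically ordinary* if $\mathcal P$ has lower density $\varkappa>0$.

We have $\varkappa=1$ for the universal families of principally polarized abelian varieties [27] and of smooth complete intersections [28]. An abelian scheme over a smooth $B$ is generically ordinary as soon as one fibre has complex multiplication. Indeed, ordinarity is an open condition, and all conjugates of that fibre are ordinary above the primes that split completely in a suitable number field.

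Fix a dominant rational map $f:B\dashrightarrow\mathbb A^d$, and measure the height of a point $b$ by $H(f(b))$. Where $f$ is defined, this is bounded by a constant times a power of any ample height.

**Theorem 3.** *Let $X\to B$ be generically ordinary. There are a constant $\gamma$ and a dense open set $B_0\subset B$ with the following property. For $0<\theta\le\varkappa$ and $H\ge1$, the images under $f$ of all points $b\in B_0(\overline{\mathbb Q})$ with*
$$H(f(b))\le H,\qquad o(X_b)\le\varkappa-\theta$$
*lie on a hypersurface of degree $O_\theta(H^{\gamma/\theta^2})$.*

*In particular, the algebraic points of bounded height whose fibres have only finitely many ordinary primes are not Zariski dense in $B$.*

*Proof.* Choose $B_0$ finite and étale over an open set $U\subset\mathbb A^d$. Apply Lemma 5 to the composite $X|_{B_0}\to U$, shrinking $U$ and $B_0$ as needed. Its fibres are disjoint unions of fibres of $X$. Hence $y_p\ne0$ for large $p\in\mathcal P$, and we obtain a family of solutions indexed by these primes.

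For each $b\in B_0(\overline{\mathbb Q})$ and all large $p\in\mathcal P$ we have
$$\theta_p(f(b))\ge1-o_p(X_b).$$
Thus $o(X_b)\le\varkappa-\theta$ implies $\theta(f(b))\ge\theta$. Theorem 1 gives the assertion with $\gamma=2d\delta e+1$. For the last statement take $\theta=\varkappa$. ∎

**Corollary 1.** *If $B$ is a curve, only $O(H^{\gamma/\varkappa^2})$ algebraic points of height at most $H$ have a fibre with finitely many ordinary primes. Each such point satisfies*
$$\log H(f(b))\ge\frac{\varkappa^2}\gamma\log[\mathbb Q(b):\mathbb Q]-O(1).$$

*Proof.* The first statement is the case $d=1$ of Theorem 3. The second follows because the conjugates of such a point have the same property and the same height. ∎

**Corollary 2.** *Let $B$ be open in $\mathbb A^d_{\mathbb Q}$, with $f$ the inclusion. Let $0<\theta\le\varkappa$, and let $K$ be any number field of degree greater than $\gamma/\theta^2$. Consider the $b\in\mathcal O_K^d$ all of whose coordinates are at most $H$ in every complex embedding. The proportion of them with $o(X_b)>\varkappa-\theta$ tends to $1$ as $H\to\infty$.*

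*Proof.* These points have height at most $H$ and form a grid with $M\gg H^{[K:\mathbb Q]}$ values of each coordinate. A hypersurface of degree $\Omega$ contains at most a proportion $\Omega/M$ of the grid. ∎

We finish with a family whose constants are small enough to reach $\mathbb Q$.

**Theorem 4.** *Let $g\ge2$, let $C_u$ be the curve $y^2=x^{2g+1}+ux+u$, and put*
$$\gamma_g=\frac{g^2(g+1)}{8g+4}.$$
*For $0<\theta\le1$, the number of $u\in\overline{\mathbb Q}$ with $H(u)\le H$ and $o(C_u)\le1-\theta$ is $O(H^{\gamma_g/\theta^2+\varepsilon})$.*

*In particular, for $g=3$ the ordinary primes of $C_u$ have positive upper density for all but $O(H^{9/7+\varepsilon})$ rational $u$ of height at most $H$. For almost all rational $u$, this upper density exceeds $0.19$.*

*Proof.* Put $r=2g+1$, and consider the curves $y^2=x^r+ax+b$. For $ab\ne0$, the substitution $x\mapsto(b/a)x$ shows that such a curve is a quadratic twist of $C_u$ with $u=a^r/b^{r-1}$.

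We first compute $\delta$. For $(a,b)\ne(0,0)$ the trinomial has no triple root and at most one double root, so the curve is stable. Put $a=\alpha^{4g}$ and $b=\beta^{4g+2}$. The action
$$(x,y,\alpha,\beta)\mapsto(\tau^2x,\tau^ry,\tau\alpha,\tau\beta)$$
descends these curves to a stable family over the line with coordinates $(\alpha:\beta)$.

The differentials $x^i\,dx/y$, $0\le i<g$, form a basis of the sections of the dualizing sheaf on every fibre. They have weights $-(2g-1-2i)$. So the Hodge bundle has degree
$$\sum_{i=0}^{g-1}(2g-1-2i)=g^2 .$$
The map $u=(\alpha/\beta)^{4gr}$ has degree $4gr$. A further cover removing the twist multiplies both degrees by the same number. Lemma 5 gives
$$\delta=\frac g{8g+4},\qquad2\delta e=\gamma_g .$$

Next we show that $y_p\neq0$ for all large $p$. The polynomial $x^r+x$ has $r-1$ distinct critical values. So the pencil $y^2=x^r+x+b$ has the full monodromy group of the singularity $A_{2g}$, which has finite index in $\mathrm{Sp}_{2g}(\mathbb Z)$ by A'Campo [29]. Hence the monodromy of $C_u$ is Zariski dense in $\mathrm{Sp}_{2g}$, and the primitive part of $\Lambda^g\mathcal H^1$ is an irreducible connection.

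The derivatives of $\beta_1$ therefore span the primitive part over $\mathbb Q(u)$, and so over $\mathbb F_p(u)$ for large $p$. If $y_p=0$, the horizontal kernel of $\phi_p$ contains $\beta_1$, and hence the whole primitive part. But $\phi_p$ is non-zero on the determinant of a Lagrangian complement of $\mathrm{Con}_0$, and that determinant is primitive. Thus $y_p\ne0$.

Theorem 1 now applies with $\mathcal P$ containing all large primes, and gives the first assertion. We have $\gamma_3=9/7$. Taking $\theta=1$ gives the second assertion. Taking $\theta=0.81$, for which $\gamma_3/\theta^2<2$, gives the third. ∎

**Remark 1.** By the monodromy computation and Hilbert's irreducibility theorem, for almost all rational $u$ the $2$-adic Galois image of the Jacobian of $C_u$ is open in $\mathrm{GSp}_{2g}$. So Theorem 4 supplies abelian threefolds over $\mathbb Q$ with no extra endomorphisms and with infinitely many ordinary primes. For arbitrary $g$, it shows for instance that $u=2^{1/k}+3^{1/k}$ gives infinitely many ordinary primes for all but finitely many $k$.

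**Remark 2.** The theorems bound the exceptional sets but do not determine them, so they do not prove Serre's conjecture for a prescribed variety. Over a field other than $\mathbb Q$, the quantity $o(V)$ counts primes by residue characteristic and local degree. Its positivity gives infinitely many ordinary primes, but not a positive Dirichlet density.
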